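\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\fie}{\varphi}

\numberwithin{equation}{section}

\title[Surfaces with $p_g=2q-3$]{On surfaces with $p_g=2q-3$ and the inequality $p_g>q^2/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give short proofs of the theorems of Mendes Lopes and Pardini on minimal surfaces of general type with $p_g=2q-3$, $q\ge 5$. The main point is that, by the Hodge index theorem, a surface with $q\ge 3$ and no fibration onto a curve of genus $\ge 2$ satisfies $p_g>q^2/4$. This also gives a new proof of the recent theorem of Du and Ling for $q\ge 6$.
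\end{abstract}
\maketitle

\section{Introduction}
A surface with many $1$-forms and few $2$-forms tends to be fibred. The classical instance is due to Castelnuovo and De Franchis: a surface with no irrational pencil of genus $\ge 2$ has $p_g\ge 2q-3$.

This note concerns the surfaces on the line $p_g=2q-3$. For $q=3$ they are classified in \cite{ccm}, \cite{hp} and \cite{pirola}, and those without a pencil of genus $\ge2$ are the symmetric squares of curves of genus $3$. For $q=4$ they satisfy $K^2\ge 8\chi$ by \cite{bnp}, and Schoen's surfaces are examples without such a pencil (\cite{schoen}, \cite{cmr}).

For $q\ge 5$, Mendes Lopes and Pardini \cite{mp} obtained the three results below, all of which we reprove. In them $S$ is a minimal complex surface of general type with irregularity $q\ge 5$ and $p_g(S)=2q-3$. The first deals with the fibred case:

\begin{thm}\label{pencil}
Suppose that $f\colon S\to B$ is an irrational pencil of genus $\ge 2$. Then $K_S^2=8\chi(S)$, and one of the following holds:
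\begin{enumerate}
\item $S$ is a product of two curves, both of genus $3$;
\item $S$ is the quotient of $C\times F$ by a diagonal action of $\Z_2$, where $g(C)=2q-3$, $g(F)=2$, the action on $C$ is free and $F/\Z_2$ is elliptic. The pencil $f$ is the natural map onto $B=C/\Z_2$; it has genus $q-1$ and fibre $F$.
\end{enumerate}
\end{thm}

The second makes no assumption on pencils:

\begin{thm}\label{inequality} The surface $S$ has the following properties:
\begin{enumerate}
\item $K_S^2\ge 7\chi(S)-1$;
\item when $K_S^2<8\chi(S)$, the fixed part of $|K_S|$ is nonzero and the canonical map has degree $1$ or $3$;
\item when $\chi(S)\ge 5$ and $K_S^2<8\chi(S)-6$, the canonical map has degree $1$.
\end{enumerate}
\end{thm}

The third gives the degree of the Albanese map:

\begin{prop}\label{albmap}
The Albanese map of $S$ has degree $2$ onto its image for the surfaces of Theorem \ref{pencil}, (2), and degree $1$ in every other case.
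\end{prop}

The proof of Theorem \ref{inequality} in \cite{mp} goes through the possible degrees of the canonical map. It rests on the theorem of \cite{bnp} on generalized Lagrangian surfaces, Debarre's form of the Castelnuovo inequality, theorems of Beauville and Xiao on canonical images, the theory of surfaces of small degree and the Miyaoka--Yau inequality.

It is now known that $S$ always has a pencil of genus $\ge 2$, but the proofs are longer. Mendes Lopes, Pardini and Pirola \cite{q5} settled the case $q=5$, using \cite{mp}, \cite{bnp} and \cite{cp}. For $q\ge 6$ they showed in \cite{q6} that without such a pencil the canonical map is birational. Starting from this, Du and Ling \cite{dl} recently settled the case $q\ge 6$ by a study of linear sections of Grassmannians and their Chern classes.

Our approach is to replace the linear bound of Castelnuovo and De Franchis by a quadratic one, which to our knowledge is new:

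\begin{thm}\label{quadratic}
Let $S$ be any smooth complex projective surface with irregularity $q\ge 3$ and no irrational pencil of genus $\ge 2$. Then
$$p_g(S)>\frac{q^2}{4}.$$
\end{thm}

The proof uses only the Castelnuovo--De Franchis theorem and the index theorem. Since $2q-3\le q^2/4$ for $q\ge 6$, the theorem of Du and Ling follows at once, and Theorem \ref{inequality} is reduced to the case $q=5$. In that case the canonical image lies in a quintic Del Pezzo threefold, as observed in \cite{q5}, and we conclude by adjunction and by counting the zeros of a $1$-form. None of the results listed above as ingredients of \cite{mp} enters our proof of Theorem \ref{inequality}. We neither use nor reprove the non-existence theorem of \cite{q5}.

For Theorem \ref{pencil} we start from the same two inequalities as \cite{mp}, and the gain is smaller: the enumeration of groups and the structure theory of abelian covers are no longer needed.

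Two standard devices appear in the proof of Theorem \ref{quadratic}. One is the Bergman kernel. The other is the choice of a hermitian product by minimization, in the manner of Kempf and Ness \cite{kn} and of the balanced metrics of \cite{bly} and \cite{donaldson}.

By the examples recalled above, Theorem \ref{quadratic} is sharp for $q=3$ and $q=4$. For large $q$, symmetric squares of curves only give $p_g=q(q-1)/2$, so we ask:
\smallskip

{\bf Question.} {\em Is $1/4$ the best constant in Theorem \ref{quadratic} as $q\to\infty$?}

\subsection{Notation and assumptions}
We work over $\C$. An {\em irrational pencil of genus $b$} is a morphism with connected fibres onto a smooth curve of genus $b>0$. Except in \S \ref{sec:quadratic}, $S$ is minimal of general type with $p_g=2q-3$ and $q\ge 5$, so that $\chi(S)=q-2$.

We set $V:=H^0(\Omega^1_S)$ and we write $V_x$ for the space of $1$-forms that vanish at $x\in S$. The space $H^0(K_S)$ carries the hermitian norm $\|\si\|^2=\int_S\si\wedge\bar\si$. For closed real $(1,1)$-forms we write $\ga\cdot\theta:=\int_S\ga\wedge\theta$ and $\ga^2:=\ga\cdot\ga$. The index theorem says that if $\ga^2>0$, then $\ga^2\theta^2\le(\ga\cdot\theta)^2$, with equality only if the class of $\theta$ is a multiple of the class of $\ga$.

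For $\eta\in V$ we put $\hat\eta:=i\eta\wedge\bar\eta$. This is a closed real $(1,1)$-form, and $\hat\eta\wedge\hat\xi=(\eta\wedge\xi)\wedge\overline{(\eta\wedge\xi)}$. If $S$ has no irrational pencil of genus $\ge 2$, the Castelnuovo--De Franchis theorem gives:
\begin{equation}\label{cdf}
\hat\eta\cdot\hat\xi=\|\eta\wedge\xi\|^2>0\quad\text{for all independent }\eta,\xi\in V.
\end{equation}
Both theorems can be found in \cite[Ch. IV]{bhpv}.

\section{Proof of Theorem \ref{pencil}}
Let $b\ge 2$ be the genus of $B$ and $g\ge 2$ the genus of a general fibre $F$. We use two standard facts on fibrations of minimal surfaces of general type (\cite[pp. 343--344]{appendix}):
\begin{itemize}
\item $\chi(S)\ge (b-1)(g-1)$, with equality only if $f$ is a holomorphic fibre bundle;
\item $q\le b+g$, with equality only if $S=B\times F$.
\end{itemize}

\begin{proof}
The condition $\chi(S)=q-2$ can be written as
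$$\bigl[\chi(S)-(b-1)(g-1)\bigr]+\bigl[b+g-q\bigr]+(b-2)(g-2)=1,$$
where the three summands are nonnegative integers. If the second one vanishes, then $S=B\times F$, so the first one vanishes too and $b=g=3$.

Otherwise $f$ is a fibre bundle, $q=b+g-1$ and $(b-2)(g-2)=0$. Since $\Aut(F)$ is finite, we have $S=(C\times F)/G$, where $G\subseteq\Aut(F)$ is the monodromy group and $C\to B$ is the corresponding \'etale $G$-cover. Counting invariant $1$-forms, we get $g(F/G)=q-b=g-1$. So $G$ is nontrivial and the Hurwitz formula gives $2g-2\ge 2(2g-4)$, that is, $g\le 3$. Hence $b=q-g+1\ge 3$, which forces $g=2$ and $b=q-1$.

Let $k\ge 1$ be the number of branch points of $F\to F/G$. The Hurwitz formula now gives $2\ge k|G|/2$. Thus $|G|\le 4$ and $G$ is abelian. On a once punctured elliptic curve the loop around the puncture is a commutator, so $k\ne 1$. Therefore $G=\Z_2$ and $g(C)=2b-1=2q-3$.

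In both cases $S$ has a finite \'etale cover which is a product of curves, so $K_S^2=8\chi(S)$.
\end{proof}

\section{Proof of Theorem \ref{quadratic}}\label{sec:quadratic}
To a hermitian product $h$ on $V$ we associate the form $\ga_h:=\hat\eta_1+\dots+\hat\eta_q$, where $\eta_1,\dots,\eta_q$ is an $h$-orthonormal basis. In the same way, an orthonormal basis $\si_1,\dots,\si_{p_g}$ of $H^0(K_S)$ gives the Bergman form $\beta:=\sum\si_k\wedge\bar\si_k$, whose integral is $p_g(S)$. Neither form depends on the choice of the basis. We are going to compare $\ga_h\wedge\ga_h$ with $\beta$ point by point, for a suitable $h$.

\begin{proof}
\underline{Step 1:} {\em There is a product $h$ such that $\ga_h\cdot\hat\eta=\ga_h^2/q$ for every unit vector $\eta\in V$.}\newline
Fix a product $h_0$ and consider the products $h$ with the same determinant as $h_0$. For each of them we can write $\ga_h=\sum t_j\hat e_j$, where $e_1,\dots,e_q$ is an $h_0$-orthonormal basis, $t_1\ge\dots\ge t_q>0$ and $t_1\cdots t_q=1$. By \eqref{cdf} and compactness, there is $\varepsilon>0$ such that $\|e\wedge e'\|^2\ge\varepsilon$ for all $h_0$-orthonormal pairs $e,e'$. Since $t_1t_2^{q-1}\ge 1$, we have:
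$$\ga_h^2\ge 2\varepsilon\, t_1t_2\ge 2\varepsilon\, t_1^{(q-2)/(q-1)}.$$
So an upper bound on $\ga_h^2$ bounds $t_1$ from above, and hence $t_q$ away from $0$. It follows that $\ga_h^2$ attains its minimum at some $h$.

Take any orthonormal basis $\eta_1,\dots,\eta_q$ for this $h$. Rescaling $\eta_j$ by $e^s$ and $\eta_k$ by $e^{-s}$ gives an orthonormal basis for another product with the same determinant. Differentiating at $s=0$, we find $\ga_h\cdot\hat\eta_j=\ga_h\cdot\hat\eta_k$. The $q$ numbers $\ga_h\cdot\hat\eta_j$ add up to $\ga_h^2$, and the claim follows.

From now on we fix this $h$ and write $\ga:=\ga_h$. Note that $\ga^2>0$.
\medskip

\underline{Step 2:} {\em $p_g(S)\ge q^2/4$.}\newline
Let $U\subseteq S$ be the Zariski open set where $V$ generates $\Omega^1_S$; it is nonempty by \eqref{cdf}. For $x\in U$ choose an orthonormal basis of $V$ with $\eta_3,\dots,\eta_q\in V_x$, and set
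$$\theta_x:=\hat\eta_1+\hat\eta_2,\qquad \si:=\eta_1\wedge\eta_2.$$
The global form $\theta_x$ depends only on $x$, and $\theta_x^2=2\|\si\|^2$. By the index theorem and Step 1:
\begin{equation}\label{index}
\theta_x^2\le\frac{(\ga\cdot\theta_x)^2}{\ga^2}=\frac{4\ga^2}{q^2}.
\end{equation}
Completing $\si/\|\si\|$ to an orthonormal basis of $H^0(K_S)$, we see that $\si\wedge\bar\si\le\|\si\|^2\beta$. The forms $\ga$ and $\theta_x$ agree at $x$, so at that point we have:
\begin{equation}\label{pointwise}
\ga\wedge\ga=2\,\si\wedge\bar\si\le\theta_x^2\,\beta\le\frac{4\ga^2}{q^2}\,\beta.
\end{equation}
Integrating the first and last terms over $U$ gives $\ga^2\le 4\ga^2p_g(S)/q^2$, as required.
\medskip

\underline{Step 3:} {\em Equality does not hold.}\newline
Suppose that $p_g(S)=q^2/4$. By continuity \eqref{pointwise} is then an equality at every $x\in U$, and so is \eqref{index}. Hence the cohomology class of $\theta_x$ is that of $2\ga/q$, and does not depend on $x$.

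Fix $x_0\in U$ and an orthonormal basis of $V$ with $\eta_3,\dots,\eta_q\in V_{x_0}$. Near $x_0$ write $\eta_j=y_j\eta_1+z_j\eta_2$ for $j\ge 3$, where $y_j,z_j$ are holomorphic functions vanishing at $x_0$. The forms $\eta_j-y_j(x)\eta_1-z_j(x)\eta_2$ span $V_x$, so its orthogonal complement has the basis
$$\xi_1=\eta_1+\sum_{j\ge 3}\overline{y_j(x)}\,\eta_j,\qquad \xi_2=\eta_2+\sum_{j\ge 3}\overline{z_j(x)}\,\eta_j.$$
Take holomorphic coordinates centred at $x_0$ and expand in the coordinates of $x$ and their conjugates, modulo the ideal generated by the monomials that involve both kinds of variables. Modulo this ideal the Gram matrix of $\xi_1,\xi_2$ is the identity, so $\theta_x$ is congruent to $\hat\xi_1+\hat\xi_2$. Since the class of $\theta_x$ is constant, the nonconstant holomorphic part of its expansion is zero. That is, for all $x$ near $x_0$:
\begin{equation}\label{relation}
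\sum_{j\ge3}\bigl[(y_j(x)\eta_1+z_j(x)\eta_2)\wedge\bar\eta_j\bigr]=0\quad\text{in }H^2(S,\C).
\end{equation}

Let $W\subseteq\C^{q-2}\oplus\C^{q-2}$ be the span of the vectors $(y(x),z(x))$. For $(s,t)\in\C^2\setminus\{0\}$ define $\pi_{s,t}\colon W\to\C^{q-2}$ by $(y,z)\mapsto sy+tz$, and put $\eta:=t\eta_1-s\eta_2$.

The map $\pi_{s,t}$ is surjective. Indeed, an identity $\sum u_j(sy_j+tz_j)=0$ with constant $u_j$ means that $\eta\wedge\sum u_j\eta_j=0$, and then $u=0$ by \eqref{cdf}.

It is also injective. An element of its kernel has the form $(tu,-su)$, and by \eqref{relation} the form $\eta\wedge\bar\xi$ is exact, where $\xi:=\sum\bar u_j\eta_j$. Hence $\hat\eta\cdot\hat\xi=0$, and again $u=0$ by \eqref{cdf}.

So $\det\pi_{s,t}$ is a binary form of degree $q-2\ge 1$ with no zero on $\pp^1$, which is absurd.
\end{proof}

\section{Proofs of Theorem \ref{inequality} and Proposition \ref{albmap}}

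\begin{proof}[Proof of Theorem \ref{inequality}]
There is nothing to prove if $K_S^2\ge 8\chi(S)$. So by Theorem \ref{pencil} we need only consider surfaces with no irrational pencil of genus $\ge 2$. For these Theorem \ref{quadratic} gives $(q-2)(q-6)<0$, hence
$$q=5,\qquad p_g(S)=7,\qquad\chi(S)=3.$$
Let $\fie\colon S\dashrightarrow\Si\subset\pp^6$ be the canonical map onto its image. It is enough to show that if $K_S^2<24$, then $\fie$ is birational, $K_S^2\ge 20$ and $|K_S|$ has a fixed component.
\medskip

\underline{Step 1} (cf. \cite[\S 3]{q5}): {\em $\Si$ is a surface, cut out on the Grassmannian $\G\subset\pp^9$ of $2$-planes in $V^*$ by three hyperplanes and a hypersurface of degree $m\ge 2$.}\newline
Recall that $\G$ is arithmetically Cohen--Macaulay of dimension $6$ and degree $5$, with $\omega_{\G}=\OO_{\G}(-5)$. Let $N$ be the kernel of $\bigwedge^2V\to H^0(K_S)$. By \eqref{cdf}, $\pp(N)$ misses the $6$-dimensional variety of simple tensors, so $\dim N\le 3$. Hence $\dim N=3$ and $\bigwedge^2V\to H^0(K_S)$ is onto. Therefore $V$ generates $\Omega^1_S$ exactly outside the base locus of $|K_S|$, and there $\fie$ sends $x$ to the annihilator of $V_x$. In particular $\Si$ lies in the linear section $X\subset\G$ defined by $N$.

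If a hyperplane $\kappa\in\bigwedge^2V$ is tangent to $\G$ at a plane $T$, then $\kappa\in\bigwedge^2T^0$, where $T^0\subset V$ is the annihilator of $T$. Since $\dim T^0=3$, such a $\kappa$ is simple. So no hyperplane in $\pp(N)$ is tangent to $\G$, and $X$ is a smooth threefold. It is projectively normal, and $\Pic(X)$ is generated by $\OO_X(1)$ by the Lefschetz theorem. As $\Si$ spans $\pp^6$, it only remains to check that $\Si$ is not a curve.

If it were, a component $\Gamma$ of a general fibre of $\fie$ would be a curve with $\Gamma^2\ge 0$ along which $V_x$ is constant. For independent $\eta,\xi\in V_x$ we would have $(\hat\eta+\hat\xi)^2>0$ and $(\hat\eta+\hat\xi)\cdot\Gamma=0$, against the index theorem.
\medskip

\underline{Step 2:} {\em If $K_S^2<30$, then $\fie$ is birational, $m\ge 4$ and $K^2_S\ge 20$.}\newline
Let $d$ be the degree of $\fie$. Since $K_S$ is nef, we have:
\begin{equation}\label{degree}
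K_S^2\ge d\deg\Si=5dm.
\end{equation}
Hence $d\le 2$. Let $\nu\colon Y\to\Si$ be a desingularization. We claim that $p_g(Y)=7$. This is clear for $d=1$. For $d=2$ we adapt Step 4 of \cite[\S 3]{mp}. The covering involution acts on $H^0(K_S)$ as a scalar. One of its eigenspaces in $V$ contains two independent forms, whose product is a nonzero invariant $2$-form. So all $2$-forms are invariant, and they descend to $Y$.

By adjunction we have an inclusion
$$\nu_*\omega_Y\subseteq\omega_\Si=\OO_\Si(m-2).$$
Thus $m\ge 3$, and $d=1$ by \eqref{degree}.

Suppose that $m=3$. By Step 1, $\Si$ is arithmetically Cohen--Macaulay, so $h^0(\OO_\Si(1))=7$ and $h^1(\OO_\Si(1))=0$. The subsheaf $\nu_*\omega_Y$ contains all the sections of the globally generated sheaf $\OO_\Si(1)$, so the two sheaves are equal. Since $R^1\nu_*\omega_Y=0$ by Grauert--Riemenschneider vanishing, we obtain $q=h^1(\omega_Y)=h^1(\OO_\Si(1))=0$, a contradiction. Hence $m\ge 4$, and $K_S^2\ge 20$ by \eqref{degree}.
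\medskip

\underline{Step 3:} {\em If $K_S^2<24$, then $|K_S|$ has a fixed component.}\newline
By Step 2 and \eqref{degree} we have $d=1$ and $m=4$. Suppose that the base locus of $|K_S|$ is finite. If all $1$-forms vanished at some point, every canonical curve would be singular there, giving $K_S^2\ge 4+\deg\Si=24$. So a general $\eta\in V$ vanishes at none of the base points.

Blow up over the base points to make $\fie$ a morphism, and let $\mathcal E$ be the pull back of the dual of the tautological subbundle of $\G$. This rank $2$ bundle is generated by $V$, so the general section $\eta$ has $c_2(\mathcal E)$ zeros, all simple. On $\G$ the zero locus of $\eta$ is the Grassmannian of $2$-planes in $\ker\eta\cong\C^4$, which is a $4$-dimensional quadric. Hence $c_2(\mathcal E)=2m=8$ by Step 1.

Away from the base points $\mathcal E$ and $\Omega^1_S$ are the same quotient of $V\otimes\OO_S$. So the $1$-form $\eta$ has at most $8$ zeros, all simple, and $c_2(S)\le 8$. Noether's formula gives $K_S^2=36-c_2(S)\ge 28$, a contradiction.
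\end{proof}

\begin{proof}[Proof of Proposition \ref{albmap}]
Let $\al\colon S\to A$ be the Albanese map. For a product of two curves of genus $3$ it is an embedding.

In case (2) of Theorem \ref{pencil}, the double cover $S\to B\times(F/\Z_2)$ factors through $\al$, so $\deg\al\le 2$. Its covering involution acts trivially on $V$ and has fixed points, hence it preserves the fibres of $\al$. So $\deg\al=2$.

Finally, suppose that $S$ has no irrational pencil of genus $\ge 2$. Then $q=5$, and $K_S^2\le 9\chi(S)=27$ by the Miyaoka--Yau inequality. By Steps 1 and 2 above, every $2$-form on $S$ comes from $A$ and $\fie$ is birational. So $\fie$ factors through $\al$, and $\al$ is birational onto its image.
\end{proof}

\end{document}
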